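\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}
\title[Existence of Yang-Mills connections]{Existence of Yang-Mills connections over four manifolds with arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every principal bundle over a closed oriented Riemannian four manifold carries a Yang-Mills connection, provided that the structure group is simple, simply connected and of rank at least two. For every simple group, we show that the infimum of the Yang-Mills functional is attained whenever it exceeds the topological bound. It follows that the infimum is attained on every bundle whose instanton number lies strictly between $-1$ and $1$. On a large class of simply connected manifolds this gives, for every metric, irreducible minimizers which are not instantons. Finally, we use the Yang-Mills $\alpha$-flow to find irreducible nonminimal $SU(2)$ solutions for every metric on a semidefinite four manifold with $b_1>0$.
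\end{abstract}
\keywords{Yang-Mills connections, minimizing sequences, min-max, Yang-Mills $\alpha$-flow}
\maketitle

\section{Introduction}

Let $M$ be a closed, connected, oriented Riemannian four manifold. Let $P$ be a principal bundle over $M$ whose structure group $G$ is compact and connected, with simple Lie algebra. The critical points of
\[
YM(A)=\int_M\abs{F_A}^2dv
\]
are the {\it Yang-Mills connections} on $P$, and they are characterized by the equation $D_A^*F_A=0$. With the normalization of Subsection \ref{ss:bundles}, the Chern-Weil formula reads
\begin{equation}\label{eqn:CW}
YM(A)=8\pi^2\kappa(P)+2\norm{F_A^+}_{L^2}^2=-8\pi^2\kappa(P)+2\norm{F_A^-}_{L^2}^2,
\end{equation}
where $\kappa(P)$ is the instanton number. Hence $YM\geq 8\pi^2\abs{\kappa(P)}$. Equality holds exactly for the {\it instantons}, that is, the anti-self-dual (ASD) and the self-dual (SD) connections.

The basic question of the variational theory is whether a {\it given} bundle carries a Yang-Mills connection for a {\it given} metric. Taubes \cite{T1,T2,T5} constructed instantons when $\abs{\kappa(P)}$ is large, but for small $\abs{\kappa(P)}$ there are often none. Sedlacek \cite{Se} showed that a minimizing sequence converges weakly to a Yang-Mills connection. However, the limit may lie on another bundle and may be flat. Hong, Tian and Yin \cite{HTY} followed the approach of Sacks and Uhlenbeck \cite{SU} and studied the gradient-type flow of
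\[
YM_\alpha(A)=\int_M(1+\abs{F_A}^2)^\alpha dv,\qquad \alpha>1.
\]
They obtained critical points of $YM_\alpha$ on every bundle, as well as an energy identity for minimizing sequences of $YM$. The possible change of the bundle as $\alpha\to1$ remained. Waldron \cite{Wal} proved that the Yang-Mills flow exists for all time, but there too the bundle can change in the limit.

\medskip

Our first result answers the question in rank at least two.

\begin{thm}\label{thm:one}
Suppose that $G$ has rank at least two, and that either $G$ is simply connected or $H_1(M;\Z)$ is torsion free. Then, for every metric on $M$, every principal $G$-bundle over $M$ carries a smooth Yang-Mills connection. Unless $G$ is locally isomorphic to $SU(3)$ and $b_2(M)=0$, it carries a sequence of Yang-Mills connections whose energies tend to infinity.
\end{thm}

\begin{rem}
These connections have holonomy in a proper subgroup of $G$. It is classical that an SD and an ASD connection in commuting subgroups add up to a Yang-Mills connection (see \cite{BL}). We combine this idea with harmonic abelian fields and with the existence theorems of Taubes, and show that every topological type is reached.
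\end{rem}

Next, we determine when the minimization problem has a solution. Let $P_k$, for $k\in\kappa(P)+\Z$, be the bundle which agrees with $P$ outside a ball and has instanton number $k$. Set
\begin{align*}
\kappa_+&=\inf\{k\geq0:\ P_k\text{ carries an ASD connection}\},\\
\kappa_-&=\sup\{k\leq0:\ P_k\text{ carries an SD connection}\},
\end{align*}
with $\inf\emptyset=+\infty$ and $\sup\emptyset=-\infty$. Here $G$ may have rank one.

\begin{thm}\label{thm:two}
{\rm(1)} If $\kappa_-<\kappa(P)<\kappa_+$, then no minimizing sequence on $P$ produces a bubble. The infimum of $YM$ on $P$ is attained by a smooth connection, which is not an instanton.

{\rm(2)} Otherwise the infimum equals $8\pi^2\abs{\kappa(P)}$. It is then attained if and only if $P$ carries an instanton.
\end{thm}

Thus the bubbles allowed in Theorem 1.5 of \cite{HTY} can occur only when the weak limit is an instanton. The numbers $\kappa_\pm$ depend on the metric, but the following consequence does not.

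\begin{cor}\label{cor:small}
If $\abs{\kappa(P)}<1$, then the infimum of $YM$ on $P$ is attained for every metric on $M$.
\end{cor}

Bourguignon and Lawson \cite{BL} proved that a stable $SU(2)$ Yang-Mills connection on a compact oriented homogeneous four manifold is an instanton or abelian; see Stern \cite{St} for general groups. On many other manifolds the analogous statement for $SO(3)$ fails for all metrics, even for absolute minimizers.

\begin{cor}\label{cor:nonsd}
Let $M$ be simply connected. Assume either that its intersection form is definite with $b_2(M)\geq4$, or that $M$ is not spin and its signature is $4$ modulo $8$. Then there is an $SO(3)$-bundle over $M$ on which, for every metric, the infimum of $YM$ is attained, and every minimizer is irreducible and neither SD nor ASD.
\end{cor}

\medskip

Finally, we turn to Morse theory. Nonminimal $SU(2)$ solutions were found by Sibner, Sibner and Uhlenbeck \cite{SSU}, Sadun and Segert \cite{SS}, Bor \cite{Bo}, Parker \cite{Pa} and Wang \cite{Wang}. These constructions use special metrics with symmetries. Taubes \cite{T4} developed a framework for general metrics, and it was proposed in \cite{HTY} that the $\alpha$-flow should be a tool for proving existence. We use it to prove a result in which the metric is arbitrary.

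\begin{thm}\label{thm:three}
Suppose that $b_1(M)>0$, and that $b^+(M)=0$ or $b^-(M)=0$. Then, for every metric, the trivial $SU(2)$-bundle over $M$ carries an irreducible Yang-Mills connection $A$ with $0<YM(A)<16\pi^2$.
\end{thm}

This applies, for instance, to every metric on $S^1\times S^3$. On the round $S^4$ there is no solution in this range of energies \cite{GKS}.

If the intersection form is indefinite, then some line bundle has a harmonic curvature form which is neither SD nor ASD. Together with Corollary \ref{cor:nonsd} and Theorem \ref{thm:three}, this shows that a Yang-Mills $SO(3)$-connection which is not an instanton exists for every metric in two situations: when $b_1(M)>0$, and when $M$ is simply connected and is not definite with $b_2(M)\leq3$.

The proofs of Theorems \ref{thm:two} and \ref{thm:three} rest on the fact that a suitably oriented instanton can be added to a connection at a cost strictly below $8\pi^2$. This idea is due to Taubes \cite{T3}, and it parallels the work of Brezis and Coron \cite{BC} on harmonic maps. It was applied to the Dirichlet problem by Isobe and Marini \cite{IM} and was developed further in \cite{MR,DW}. We include a short proof, because we need it for all $G$ and in families.

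Our results fall short of a complete solution in rank one. For $G=SU(2)$ or $SO(3)$ and a fixed metric, the theorems of Taubes leave finitely many bundles. Theorem \ref{thm:two} settles those with $\kappa_-\leq\kappa(P)\leq\kappa_+$, and we do not decide the others. Nor do we obtain nonminimal $SU(2)$ solutions for an arbitrary metric on $S^4$.

\medskip

In Section \ref{sec:adding}, we state the known results that we use and compute the cost of adding an instanton. Section \ref{sec:existence} contains the proof of Theorem \ref{thm:one}. In Section \ref{sec:applications}, we combine the computation of Section \ref{sec:adding} with the $\alpha$-flow to prove the remaining statements.

\section{Adding an instanton to a connection}\label{sec:adding}

\subsection{Bundles and instanton numbers}\label{ss:bundles}

Each root $\gamma$ of $G$ determines a homomorphism $SU(2)\to G$, whose image we denote by $SU(2)_\gamma$. We use the invariant inner product on the Lie algebra $\mathfrak g$ which restricts to $-\tr(\xi\xi')$ on $\mathfrak{su}(2)_\gamma$ when $\gamma$ is long. For forms, $\abs{dx^1\wedge dx^2}=1$. Then (\ref{eqn:CW}) defines $\kappa$. It equals $c_2$ for $SU(2)$ and $-p_1/4$ for $SO(3)$.

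A $G$-bundle over $M$ is determined by $\kappa$ and by a class $\eta\in H^2(M;\pi_1(G))$; see the appendix of \cite{Se}. For fixed $\eta$, the values of $\kappa$ form a coset of $\Z$. Modifying the bundle over a ball by a map $S^3\to SU(2)$ of degree $m$, composed with the homomorphism of $\gamma$, preserves $\eta$ and changes $\kappa$ by $d_\gamma m$. Here $d_\gamma$ is a positive integer, and $d_\gamma=1$ if $\gamma$ is long. For $SO(3)$ we have $\eta=w_2$. If $w_2$ has an integral lift $c$, then the possible values of $p_1$ are the integers congruent to $c^2$ modulo $4$ \cite{DoW}.

\subsection{Known results}

\begin{thm}[Taubes \cite{T1,T2,T5}; see also \S7.2 of \cite{DK}]\label{thm:taubes}
Fix a metric on $M$.

{\rm(1)} For each $w\in H^2(M;\Z_2)$ there is $k_0$ such that every $SO(3)$-bundle with $w_2=w$ and $\kappa\geq k_0$ carries an ASD connection.

{\rm(2)} If $b^+(M)=0$, then every $SU(2)$-bundle with $\kappa\geq1$ carries an ASD connection. For $\kappa=1$, such a connection is obtained by grafting the standard instanton, at a small fixed scale, onto the product connection, and then adding a correction term. The result depends smoothly on the point and the oriented frame of $TM$ used for the grafting.
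\end{thm}

Reversing the orientation gives the corresponding statements for SD connections.

\begin{thm}[Gursky, Kelleher and Streets \cite{GKS}]\label{thm:gap}
A nonflat Yang-Mills connection on the trivial $SU(2)$-bundle over the round $S^4$ has energy at least $16\pi^2$.
\end{thm}

The critical points of $YM_\alpha$ are called {\it $\alpha$-connections}. They are the stationary points of the {\it $\alpha$-flow}
\begin{equation}\label{eqn:flow}
(1+\abs{F_A}^2)^{\alpha-1}\frac{\partial A}{\partial t}=-D_A^*\big((1+\abs{F_A}^2)^{\alpha-1}F_A\big).
\end{equation}
We quote from \cite{HTY}, using the numbering of the arXiv version: Theorems 1.1, 1.5, 2.5 and 4.2, and Subsections 4.2 and 4.3.

\begin{thm}[Hong, Tian and Yin]\label{thm:HTY}
{\rm(1)} Let $\alpha-1>0$ be small. For every smooth initial value, (\ref{eqn:flow}) has a unique global smooth solution, which depends continuously on the initial value. Along the solution $YM_\alpha$ is nonincreasing. Along a sequence of times tending to infinity, the solution converges smoothly, up to gauge, to an $\alpha$-connection.

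{\rm(2)} There are constants $\varepsilon_1>0$ and $C_j$, independent of $\alpha$, with the following property. If a solution has $YM\leq\varepsilon_1$ during a time interval $[T,T+1]$, then $\abs{\nabla_A^jF_A}\leq C_j$ for all $j$ at time $T+1$.

{\rm(3)} Let $m(P)$ be the infimum of $YM$ on $P$. Given a minimizing sequence, there are a smooth Yang-Mills connection $A_\infty$ on a bundle $P'$ over $M$, which is a weak limit of a subsequence, and nonflat Yang-Mills connections $B_1,\dots,B_l$ on bundles $Q_1,\dots,Q_l$ over $S^4$, with $l\geq0$, such that
\[
P=P'\#Q_1\#\cdots\#Q_l,\qquad m(P)=YM(A_\infty)+\sum_{i=1}^lYM(B_i).
\]
\end{thm}

The $B_i$ are the {\it bubbles} of the sequence.

\subsection{The energy expansion}

Fix $p\in M$ and an oriented orthonormal frame at $p$, and let $x$ be the associated normal coordinates. The constant SD forms have the basis
\[
\omega_1=dx^{12}+dx^{34},\qquad \omega_2=dx^{13}+dx^{42},\qquad \omega_3=dx^{14}+dx^{23}.
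\]
For a connection $A$ on $P$, write $F_A^+(p)=\sum_i\omega_i\otimes F_i$.

By a {\it triple} at $p$ we mean the image $e=(e_1,e_2,e_3)$ of the quaternions $(-\mathbf i,-\mathbf j,-\mathbf k)$ under an embedding $\mathfrak{su}(2)\to(\ad P)_p$ conjugate to that of a long root. Thus $[e_1,e_2]=-2e_3$, and cyclically. We set
\[
\Phi_A(p,e)=\sum_{i=1}^3\langle F_i,e_i\rangle .
\]

\begin{lem}\label{lem:glue}
Let $A$ be a smooth connection on $P$, and let $e$ be a triple at $p$. For small $\lambda>0$ there is a smooth connection $A'$ on $P_{\kappa(P)+1}$ with
\begin{equation}\label{eqn:expansion}
YM(A')=YM(A)+8\pi^2-8\pi^2\lambda^2\,\Phi_A(p,e)+O(\lambda^{12/5}).
\end{equation}
The construction depends smoothly on $A$, $p$, the frame and $e$. The error term is uniform over compact smooth families of these data.
\end{lem}

\begin{proof}
We work in the radial gauge of $A$ at $p$, so that $\abs A\leq C\abs x$. Let $\theta_i$ be the contraction of $\omega_i$ with the radial field $\sum_jx^j\partial_j$, and let $\sigma_i=\theta_i/\abs x^2$. These forms are pulled back from $S^3$, and $d\sigma_1=2\sigma_2\wedge\sigma_3$, and cyclically. Define
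\[
a=f\sum_i\sigma_i\,e_i,\qquad f=\frac{\lambda^2}{\lambda^2+\abs x^2}.
\]
With $s=\log\abs x$ we have $df/ds=-2f(1-f)$. Hence
\[
F_a=-2f(1-f)\,(ds\wedge\sigma_1-\sigma_2\wedge\sigma_3)\,e_1+\text{cyclic terms}.
\]
This form is ASD for the Euclidean metric and has energy $8\pi^2$. The connection $a$ is the standard instanton in the singular gauge. The form $\sum\sigma_ie_i$ is flat, so it equals $u^{-1}du$ for a unique map $u$ on $S^3$ with $u(1,0,0,0)=1$. After the gauge transformation $u^{-1}$, the connection $a$ extends smoothly across the origin. We record that
\begin{equation}\label{eqn:bounds}
\abs a\leq\frac{C\lambda^2}{\abs x(\lambda^2+\abs x^2)},\qquad
\abs{F_a}\leq\frac{C\lambda^2}{(\lambda^2+\abs x^2)^2}.
\end{equation}

Let $r=\lambda^{2/5}$. Fix a smooth function $\zeta_0$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Set $\zeta=\zeta_0(\abs x/r)$ and $\chi=1-\zeta_0(\abs x/\lambda)$. We define
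\[
A'=\chi A+\zeta a\quad\text{on }B_{2r}\setminus\{p\},\qquad A'=A\quad\text{outside }B_{2r}.
\]
Since $A'=a$ near $p$, it extends to a smooth connection on $P_{\kappa(P)+1}$.

On $B_{2r}$ we write $F_{A'}^+=F_A^++E_1+E_2$, where
\begin{align*}
E_1&=\big(F_{\chi A}-F_A+\zeta F_a+\chi\zeta(A\wedge a+a\wedge A)\big)^+,\\
E_2&=\big(d\zeta\wedge a+(\zeta^2-\zeta)\,a\wedge a\big)^+ .
\end{align*}
The form $F_{\chi A}-F_A$ is bounded and is supported in $B_{2\lambda}$. The metric differs from the Euclidean one by $O(\abs x^2)$, so $\abs{F_a^+}\leq C\abs x^2\abs{F_a}$. By (\ref{eqn:bounds}), it follows that $\abs{E_1}\leq C\lambda^2/(\lambda^2+\abs x^2)$. Therefore
\[
\int\abs{E_1}\,dv\leq C\lambda^2r^2,\qquad\int\abs{E_1}^2dv\leq C\lambda^4\abs{\log\lambda}.
\]

The form $E_2$ is supported in $B_{2r}\setminus B_r$, where $\abs{E_2}\leq C\lambda^2r^{-4}$. Hence $\int\abs{E_2}^2dv\leq C\lambda^4r^{-4}$. On this annulus we have
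\[
a=\lambda^2\abs x^{-4}\sum_i\theta_ie_i+O(\lambda^4r^{-5}),\qquad F_A^+=\sum_j\omega_j\otimes F_j+O(r).
\]
Moreover, $\langle\omega_j,d\abs x\wedge\theta_i\rangle=\abs x\,\delta_{ij}$ in the Euclidean metric. Since $S^3$ has volume $2\pi^2$, we obtain
\begin{align*}
\int\langle F_A^+,E_2\rangle\,dv
&=2\pi^2\lambda^2\,\Phi_A(p,e)\int_r^{2r}\frac{d}{d\rho}\zeta_0(\rho/r)\,d\rho+O(\lambda^2r+\lambda^4r^{-2})\\
&=-2\pi^2\lambda^2\,\Phi_A(p,e)+O(\lambda^2r+\lambda^4r^{-2}).
\end{align*}
Both $\lambda^2r$ and $\lambda^4r^{-4}$ are equal to $\lambda^{12/5}$, and the other errors are smaller. Thus
\[
\norm{F_{A'}^+}_{L^2}^2=\norm{F_A^+}_{L^2}^2-4\pi^2\lambda^2\,\Phi_A(p,e)+O(\lambda^{12/5}),
\]
and (\ref{eqn:expansion}) follows from (\ref{eqn:CW}). The dependence on the data is clear from the construction.
\end{proof}

\begin{lem}\label{lem:triple}
If $F_A^+(p)\neq0$, then the set of triples $e$ with $\Phi_A(p,e)>0$ is not empty. If $G=SU(2)$, this set is also connected.
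\end{lem}

\begin{proof}
Identify $(\ad P)_p$ with $\mathfrak g$, fix a triple $e$, and consider the function $h(g)=\Phi_A(p,\mathrm{Ad}_g\,e)$ on $G$. It has mean zero, because $\mathfrak g$ has no invariant vector.

The span of the orbit of $e$ is a $G$-submodule of $\mathfrak g\otimes\R^3$. Since $\mathfrak g$ is absolutely irreducible, this submodule has the form $\mathfrak g\otimes W$. The $e_i$ are linearly independent, so $W=\R^3$. Hence $h$ does not vanish identically, and it takes a positive value.

For $G=SU(2)$, the triples are parametrized by the unit quaternions modulo $\pm1$, and $h$ is a quadratic form on $\R^4$. The set $\{h>0\}\subset\R P^3$ deformation retracts onto the projective space of the sum of the positive eigenspaces. It is therefore connected.
\end{proof}

Applying Lemma \ref{lem:glue} repeatedly, with Lemma \ref{lem:triple} at the first step, we arrive at the following statement.

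\begin{cor}\label{cor:strict}
Let $A$ be a smooth connection on $P_k$ and let $j\geq1$ be an integer. Then
\[
m(P_{k+j})\leq YM(A)+8\pi^2j,
\]
and the inequality is strict unless $A$ is ASD. Similarly, $m(P_{k-j})\leq YM(A)+8\pi^2j$, and this inequality is strict unless $A$ is SD.
\end{cor}

\section{Existence on every bundle}\label{sec:existence}

\subsection{Reduction of the structure group}\label{ss:reduction}

Let $T\subset G$ be a maximal torus, let $\Lambda=\pi_1(T)$, and let $\Lambda_0\subset\Lambda$ be the coroot lattice. Then $\pi_1(G)=\Lambda/\Lambda_0$. A class $c\in H^2(M;\Lambda)$ determines a $T$-bundle $Q_c$. The invariant $\eta$ of the induced $G$-bundle is the reduction of $c$.

Under the hypotheses of Theorem \ref{thm:one}, the class $\eta(P)$ is the reduction of some $c$. If $G$ is simply connected, we take $c=0$. In the other case, the obstruction to lifting is the image of $\eta(P)$ under the Bockstein map. This is a torsion element of $H^3(M;\Lambda_0)\cong H_1(M;\Z)\otimes\Lambda_0$, so it vanishes.

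Let $R$ be a set of roots for which the subgroups $SU(2)_\gamma$, $\gamma\in R$, commute. Let $H$ be the group generated by these subgroups and $T$. Its Lie algebra is the orthogonal sum of the ideals $\mathfrak{su}(2)_\gamma$ and of the centre $\mathfrak z$. Hence there is a finite covering
\begin{equation}\label{eqn:cover}
H\longrightarrow H/[H,H]\times\prod_{\gamma\in R}SO(3).
\end{equation}

Given integers $m_\gamma$, we modify the $H$-bundle induced by $Q_c$ over a ball, using a map of degree $m_\gamma$ for each $\gamma\in R$. Call the result $Q$. Through (\ref{eqn:cover}), it determines a torus bundle and $SO(3)$-bundles $Q_\gamma$, with
\begin{equation}\label{eqn:Qgamma}
w_2(Q_\gamma)=\gamma(c)\bmod2,\qquad\kappa(Q_\gamma)=m_\gamma-\tfrac14\gamma(c)^2 .
\end{equation}
The induced $G$-bundle $Q_G$ has $\eta(Q_G)=\eta(P)$. By the Chern-Weil formula,
\begin{equation}\label{eqn:charge}
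\kappa(Q_G)=-\tfrac12(c_{\mathfrak z},c_{\mathfrak z})+\sum_{\gamma\in R}d_\gamma\,\kappa(Q_\gamma).
\end{equation}
Here $c_{\mathfrak z}$ is the component of $c$ in $H^2(M;\mathfrak z)$. The pairing combines the cup product with the invariant inner product in which the coroot of a long root has square $2$.

\begin{lem}\label{lem:assemble}
If each $Q_\gamma$ carries an instanton, then $Q_G$ carries a Yang-Mills connection with energy at least $8\pi^2\sum_\gamma\abs{\kappa(Q_\gamma)}$.
\end{lem}

\begin{proof}
By Hodge theory, the torus bundle has a connection with harmonic curvature. Since (\ref{eqn:cover}) is a covering, this connection and the instantons on the $Q_\gamma$ determine a connection on $Q$. Let $A$ be the induced connection on $Q_G$.

The curvature $F_A$ takes values in the parallel subbundle $\ad Q\subset\ad Q_G$. This subbundle is the parallel orthogonal sum of the adjoint bundles of the factors. The equation $D_A^*F_A=0$ holds in each summand, so $A$ is a Yang-Mills connection. The energies of the summands add, and the summand belonging to $\gamma$ contributes $8\pi^2d_\gamma\abs{\kappa(Q_\gamma)}$.
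\end{proof}

\subsection{Proof of Theorem \ref{thm:one}}

Let $\gamma$ be the highest root. It is long, so $d_\gamma=1$. Consequently, whatever the other data are, there is a unique integer $m_\gamma$ for which $\kappa(Q_G)=\kappa(P)$. We always make this choice, so that $Q_G\cong P$.

\medskip

{\bf Case 1:} $G$ is not of type $A_2$.

In every root system of rank at least two other than $A_2$, some simple root $\delta$ is not joined to the extra node of the extended Dynkin diagram. This root is orthogonal to $\gamma$. The vectors $\gamma\pm\delta$ are longer than $\gamma$, so they are not roots. Hence $SU(2)_\gamma$ and $SU(2)_\delta$ commute.

Take $R=\{\gamma,\delta\}$, keep $c$ fixed, and let $m_\delta\to-\infty$. By (\ref{eqn:Qgamma}) and (\ref{eqn:charge}), we have $\kappa(Q_\delta)\to-\infty$ and $\kappa(Q_\gamma)\to+\infty$, while the Stiefel-Whitney classes stay fixed. By Theorem \ref{thm:taubes}(1), $Q_\gamma$ eventually carries an ASD connection and $Q_\delta$ eventually carries an SD connection. Lemma \ref{lem:assemble} gives Yang-Mills connections on $P$ with unbounded energy.

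\medskip

{\bf Case 2:} $G$ is of type $A_2$ and $b_2(M)>0$.

Take $R=\{\gamma\}$. Choose a nonzero $\mu\in\Lambda_0$ with $\gamma(\mu)=0$; for $SU(3)$ this is the cocharacter with weights $(1,-2,1)$. Choose $y\in H^2(M;\Z)$ with $y^2\neq0$, and replace $c$ by $c+n\,y\otimes\mu$. Neither $\eta$ nor $w_2(Q_\gamma)$ depends on $n$. By (\ref{eqn:charge}),
\[
\kappa(Q_\gamma)=\tfrac12(\mu,\mu)\,y^2\,n^2+O(n)\qquad\text{as }n\to\infty .
\]
For large $n$, the bundle $Q_\gamma$ therefore carries an ASD connection if $y^2>0$, and an SD connection if $y^2<0$. We conclude as in Case 1.

\medskip

{\bf Case 3:} $G$ is of type $A_2$ and $b_2(M)=0$.

Either $G$ is simply connected or $H^2(M;\Z)=0$, so we may take $c=0$. Then $P$ is induced by the $SU(2)$-bundle with instanton number $\kappa(P)$, through the homomorphism of $\gamma$. Since $b^+=b^-=0$, this bundle carries an instanton by Theorem \ref{thm:taubes}(2) if $\kappa(P)\neq0$. It is trivial if $\kappa(P)=0$.

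\medskip

This completes the proof of Theorem \ref{thm:one}.\qed

\section{Applications of the $\alpha$-flow}\label{sec:applications}

We first treat minimizing sequences. We then prove a compactness lemma for $\alpha$-connections and use it in a min-max argument.

\subsection{Minimizing sequences}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Write $\kappa=\kappa(P)$.

Suppose first that $\kappa\geq\kappa_+$. The bundle $P_{\kappa_+}$ carries an ASD connection, whose energy is $8\pi^2\kappa_+$. Corollary \ref{cor:strict} gives $m(P)\leq8\pi^2\kappa$, and equality holds by (\ref{eqn:CW}). The case $\kappa\leq\kappa_-$ is symmetric. This proves (2).

Now let $\kappa_-<\kappa<\kappa_+$. Apply Theorem \ref{thm:HTY}(3) to a minimizing sequence, and suppose that $l\geq1$. Set $j=\sum_i\kappa(Q_i)$, so that $P'=P_{\kappa-j}$. By (\ref{eqn:CW}) on $S^4$,
\begin{equation}\label{eqn:lower}
m(P)=YM(A_\infty)+\sum_iYM(B_i)\geq YM(A_\infty)+8\pi^2\abs j .
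\end{equation}
There are three possibilities.

If $j=0$, then $A_\infty$ is a connection on $P$. The bubbles are not flat, so $YM(A_\infty)<m(P)$, which is impossible.

If $j>0$, then (\ref{eqn:lower}) and Corollary \ref{cor:strict} force $A_\infty$ to be ASD. Hence $\kappa-j\geq\kappa_+$, contrary to $\kappa<\kappa_+$.

If $j<0$, the same argument shows that $A_\infty$ is SD. Hence $\kappa-j\leq\kappa_-$, contrary to $\kappa>\kappa_-$.

Therefore $l=0$, $P'=P$ and $YM(A_\infty)=m(P)$. By the definition of $\kappa_\pm$, the minimizer is not an instanton.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small}]
By Theorem \ref{thm:two} and symmetry, we only have to consider the case $\kappa(P)\geq\kappa_+$. Then $0\leq\kappa_+\leq\kappa(P)<1$, and $\kappa(P)-\kappa_+$ is an integer. Hence $\kappa(P)=\kappa_+$, and $P$ carries an instanton.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonsd}]
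We first find a nonzero class $w\in H^2(M;\Z_2)$ whose integral lifts $c$ all satisfy
\begin{equation}\label{eqn:w}
c^2\equiv0\pmod4,\qquad c^2\neq0 .
\end{equation}
In the definite case, the intersection form is diagonal by Donaldson's theorem \cite{Do}. We let $w$ be the reduction of the sum of four distinct vectors of a diagonalizing basis. In the other case we take $w=w_2(M)$. Its lifts are characteristic, so their squares are congruent to the signature modulo $8$. In both cases (\ref{eqn:w}) holds.

By (\ref{eqn:w}), there is an $SO(3)$-bundle $P$ with $w_2=w$ and $p_1=0$. By Corollary \ref{cor:small}, the infimum on $P$ is attained. Let $A$ be a minimizer. Since $M$ is simply connected, the holonomy group of $A$ is connected. If it were a proper subgroup, then $P$ would reduce to $SO(2)$. The Euler class $c$ of the reduction would be a lift of $w$ with $c^2=p_1=0$, contradicting (\ref{eqn:w}). Thus $A$ has holonomy $SO(3)$, and in particular it is not flat. Since $\kappa(P)=0$, we get $\norm{F_A^+}_{L^2}=\norm{F_A^-}_{L^2}>0$.
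\end{proof}

\subsection{Compactness below $16\pi^2$}

\begin{lem}\label{lem:compact}
Let $\alpha_i\to1$, and let $A_i$ be smooth $\alpha_i$-connections on the trivial $SU(2)$-bundle over $M$ with $YM(A_i)\leq E<16\pi^2$. Then a subsequence converges in $C^1$, up to gauge, to a smooth Yang-Mills connection on the same bundle.
\end{lem}

\begin{proof}
The equation for an $\alpha$-connection implies
\begin{equation}\label{eqn:ineq}
\abs{D_A^*F_A}\leq C(\alpha-1)\abs{\nabla_AF_A},
\end{equation}
and this inequality is invariant under scaling. Suppose that the curvature is bounded on a ball. In the Coulomb gauges of Uhlenbeck \cite{U2} on smaller balls, $A$ is bounded in $W^{1,p}$ for any fixed $p>4$. When $\alpha-1$ is small, the right hand side of (\ref{eqn:ineq}) can be absorbed in the interior $L^p$ estimate. This gives a bound in $W^{2,p}$. Hence, wherever the curvatures of the $A_i$ are uniformly bounded, a subsequence converges locally in $C^1$ up to gauge. By (\ref{eqn:ineq}) the limit is a Yang-Mills connection, and so it is smooth in a suitable gauge.

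It remains to bound $\sup_M\abs{F_{A_i}}$. If there is no such bound, we rescale at a maximum point so that the maximum becomes $1$. By the previous paragraph, a subsequence converges to a nonflat Yang-Mills connection $B$ on $\R^4$. Since the bundle is trivial,
\[
\norm{F_{A_i}^+}_{L^2}^2=\norm{F_{A_i}^-}_{L^2}^2\leq E/2 .
\]
By Fatou's lemma, $\norm{F_B^\pm}_{L^2}^2<8\pi^2$. The connection $B$ extends to a bundle over $S^4$ by the removable singularity theorem \cite{U1}. By (\ref{eqn:CW}), the instanton number of this bundle has absolute value less than $1$, so the bundle is trivial. As $YM(B)<16\pi^2$, this contradicts Theorem \ref{thm:gap}.
\end{proof}

\subsection{A min-max argument}

We now prove Theorem \ref{thm:three}. We orient $M$ so that $b^-(M)=0$. Choose a closed $1$-form $\nu$ with integer periods and a smooth loop $\ell:S^1\to M$ with $\int_\ell\nu\neq0$. For a connection $d+A$ on the trivial $SU(2)$-bundle, define
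\[
CS(A)=\frac1{8\pi^2}\int_M\nu\wedge\tr\Big(A\wedge dA+\frac23A\wedge A\wedge A\Big)\in\R/\Z .
\]
This function is gauge invariant and is continuous in the $C^1$ topology. Along a path of connections,
\begin{equation}\label{eqn:dCS}
\frac d{d\tau}CS(A_\tau)=\pm\frac1{4\pi^2}\int_M\nu\wedge\tr\Big(\frac{\partial A_\tau}{\partial\tau}\wedge F_{A_\tau}\Big).
\end{equation}

We draw two conclusions from (\ref{eqn:dCS}). First, $CS$ is constant along paths of flat connections. The space $\mathrm{Hom}(\pi_1(M),SU(2))$ is a compact real algebraic set, so it has finitely many components, each connected by piecewise smooth paths. Hence $CS$ takes only a finite set $Z\subset\R/\Z$ of values on flat connections.

Second, let $\mathbb E$ be an $SU(2)$-bundle over $S^1\times M$ which is trivial on each slice, and let $A_\tau$, $\tau\in S^1$, be a smooth family of connections on the slices. By the Chern-Weil formula, the map $\tau\mapsto CS(A_\tau)$ has degree
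\begin{equation}\label{eqn:degree}
\pm\langle c_2(\mathbb E)\cup[\nu],[S^1\times M]\rangle .
\end{equation}

\begin{lem}\label{lem:loop}
There is such a family $A_\tau$ for which the degree (\ref{eqn:degree}) is not zero and
\[
\max_\tau YM(A_\tau)<16\pi^2 .
\]
\end{lem}

\begin{proof}
Choose oriented frames of $TM$ along $\ell$. By Theorem \ref{thm:taubes}(2), with the orientation reversed, there is a smooth family of SD connections $B_\sigma$, $\sigma\in S^1$, with $\kappa=-1$, where $B_\sigma$ is concentrated at $\ell(\sigma)$. Each has energy $8\pi^2$. The family lives on a bundle over $S^1\times M$ obtained from the trivial one by grafting along the graph of $\ell$. The second Chern class of this bundle is minus the Poincar\'e dual of the graph.

Fix a ball $U\subset M$ with a field of oriented orthonormal frames, and let
\[
Y=\{(\sigma,p,e):\ \sigma\in S^1,\ p\in U,\ e\text{ is a triple at }p,\ \Phi_{B_\sigma}(p,e)>0\}.
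\]
This is an open subset of a fibre bundle over $S^1$. We claim that the fibres of $Y\to S^1$ are nonempty and connected.

The curvature of $B=B_\sigma$ is a nonzero solution of $(D_B+D_B^*)F_B=0$, which is an equation of Dirac type. By a theorem of B\"ar \cite{Ba}, its zero set has Hausdorff dimension at most two. The complement of the zero set in $U$ is therefore nonempty and connected. The fibre of $Y$ maps onto this complement by an open map, whose fibres are nonempty and connected by Lemma \ref{lem:triple}. This proves the claim.

The projection $Y\to S^1$ has local sections. We cover $S^1$ by finitely many closed arcs carrying sections, and we join consecutive sections by paths in the fibres. After smoothing, this gives a loop $\tau\mapsto(\sigma(\tau),p(\tau),e(\tau))$ in $Y$ such that $\tau\mapsto\sigma(\tau)$ has degree one. By compactness,
\[
\Phi_{B_{\sigma(\tau)}}(p(\tau),e(\tau))\geq c_0>0\qquad\text{for all }\tau .
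\]

Apply Lemma \ref{lem:glue} to these data, with one value of $\lambda$ for all $\tau$. We obtain a family $A_\tau$ with $\kappa=0$ and
\[
YM(A_\tau)\leq16\pi^2-8\pi^2c_0\lambda^2+C\lambda^{12/5}.
\]
This is less than $16\pi^2$ when $\lambda$ is small. The family lives on a bundle $\mathbb E$ whose second Chern class is Poincar\'e dual to the graph of $p$ minus the graph of $\ell\circ\sigma$. The loop $p$ lies in the ball $U$. Hence the degree (\ref{eqn:degree}) is $\pm\int_\ell\nu\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Suppose that every Yang-Mills connection on the trivial bundle with energy less than $16\pi^2$ is flat. Let $A_\tau$ be the family of Lemma \ref{lem:loop}, and let $V$ be the volume of $M$. Choose $E$ with $\max_\tau YM(A_\tau)<E<16\pi^2$. For every $\alpha$ sufficiently close to $1$,
\begin{equation}\label{eqn:start}
\max_\tau YM_\alpha(A_\tau)\leq V+E .
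\end{equation}
We shall also use the inequality $V+YM\leq YM_\alpha$.

\medskip

{\bf Step 1:} {\it the $\alpha$-flow deforms the family to one of small energy.}

Let $0<\varepsilon<\varepsilon_1$. By Lemma \ref{lem:compact} and our assumption, any sequence of $\alpha_i$-connections with $\alpha_i\to1$ and $YM\leq E$ has a subsequence converging in $C^1$, up to gauge, to a flat connection. Hence we can fix $\alpha$ close to $1$ such that (\ref{eqn:start}) holds and every smooth $\alpha$-connection with $YM\leq E$ satisfies $YM_\alpha<V+\varepsilon$.

Let $A_\tau(t)$ be the solution of (\ref{eqn:flow}) with initial value $A_\tau$. By uniqueness the flow commutes with gauge transformations, so $A_\tau(t)$ is a continuous family on $\mathbb E$. By Theorem \ref{thm:HTY}(1), each flow line subconverges to an $\alpha$-connection with $YM\leq E$. Thus for each $\tau$ there is a time at which $YM_\alpha(A_\tau(t))<V+\varepsilon$. This inequality persists for nearby $\tau$ and for later times. Since $S^1$ is compact, there is $T$ such that
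\[
YM(A_\tau(t))<\varepsilon\qquad\text{for all }\tau\in S^1\text{ and }t\geq T .
\]

\medskip

{\bf Step 2:} {\it this is incompatible with the degree.}

By Theorem \ref{thm:HTY}(2), the connections $A_\tau(T+1)$ satisfy $\abs{\nabla_A^jF_A}\leq C_j$, with constants independent of $\varepsilon$. Fix $z\in\R/\Z$ outside $Z$. The flow is a homotopy, so the map $\tau\mapsto CS(A_\tau(T+1))$ has nonzero degree and takes the value $z$.

Letting $\varepsilon\to0$, we obtain a sequence of connections with $CS=z$, with energy tending to zero, and with all covariant derivatives of the curvature bounded. By \cite{U2}, a subsequence converges smoothly, up to gauge, to a flat connection. This flat connection has $CS=z\notin Z$, which is a contradiction.

\medskip

We conclude that the trivial bundle carries a Yang-Mills connection $A$ with $0<YM(A)<16\pi^2$. If $A$ were reducible, it would be induced by a connection on a line bundle $L$ with harmonic curvature and $c_1(L)^2=0$. Since $b^-(M)=0$, this curvature would be SD, and its $L^2$ norm would then vanish. As $A$ is not flat, it is irreducible.
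\end{proof}

\end{document}
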